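\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\br}{\mathbf R}
\newcommand{\Cal}{\mathcal}
\newcommand{\id}{\operatorname{Id}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\mn}[1]{\Vert#1\Vert}
\newcommand{\ol}{\overline}
\newcommand{\w}[1]{\langle #1\rangle}
\newcommand{\wt}{\widetilde}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exe}[thm]{Example}

\begin{document}

\title[Isometric Embeddings in the Janet Dimension]
{Smooth Local Isometric Embeddings\\in the Janet Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The subject of this paper is the local isometric embedding of $C^\infty$ metrics in the lowest possible dimension. A map $f$ from a neighborhood of the origin in $\br^n$ to $\br^s$ is isometric for the metric $g$ if
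\begin{equation}\label{iso}
(\Cal Df)_{ij}=\partial_if\cdot\partial_jf=g_{ij}\qquad 1\le i,j\le n.
\end{equation}
These are $s_n=n(n+1)/2$ equations, so the system is square in the {\em Janet dimension} $s=s_n$. Schl\"afli conjectured that it is then locally solvable, and Janet~\cite{janet} and Cartan~\cite{cartan} proved this for analytic metrics. For $C^\infty$ metrics, Greene~\cite{greene} and Gromov and Rokhlin~\cite{gr} obtained local solutions when $s=s_n+n$. A generic metric has none when $s<s_n$, see~\cite{gr}.

In the Janet dimension, the $C^\infty$ problem has been studied for small $n$. When $n=2$ there are solutions under conditions on the curvature, and a metric without any local solution has recently been constructed in~\cite{openai}. When $n=3$ there are solutions unless both the curvature and its first derivatives vanish at the point, see~\cite{bgy, nm, poole} and the proof by symmetric positive systems in~\cite{ccswy}. When $n=4$ there are solutions for generic metrics, see~\cite{bgy, gy, nm}. These proofs invert the linearized system and use the Nash--Moser theorem. For $n\ge5$ one meets the obstacle that the characteristic variety of the linearized system has singular points, see Bryant, Griffiths and Yang~\cite{bgy} and Han and Khuri~\cite{hk}.

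Our main result is that {\em every $C^\infty$ Riemannian metric in dimension $n\ge4$ has local $C^\infty$ isometric embeddings in $\br^{s_n}$}, see Theorem~\ref{mainthm}. No condition on the curvature is needed, and the result extends to indefinite metrics. The case $n=3$ is not covered. The case $n=4$ is the subject of a recent preprint by Long~\cite{long}, and we claim no priority for it. Long cites a preprint by Wang~\cite{wang} on embeddings in optimal dimension, which we have not seen and cannot compare with.

We start from Dencker's treatment in~\cite{de} of square systems with variable multiplicities. He does not diagonalize the symbol $P$. Instead he asks for a symmetrizer $M$ and a vector field $V$ such that $\im MP\ge-CP^*P$ and
\begin{equation}\label{qs}
\re\w{M(VP)u,u}\ge c\mn u^2-C\mn{Pu}^2\qquad c>0.
\end{equation}
Positivity is thus required only on the kernel, whatever its dimension, and solvability follows by using an exponential weight and the sharp G\aa rding inequality. We use this argument at the simple characteristics, see Proposition~\ref{solver}. At the singular points there is in general no symmetrizer, see Example~\ref{nosym}. There we keep the inequality~\eqref{qs}, but let the {\em quadratic} term of~\eqref{iso} supply the form that is positive on the kernel, see Definition~\ref{admdef}. A modulated wave at a simple characteristic contributes to the metric at the covectors that are conormal to its rays. When these contributions are positive on the kernel, they form an elliptic system together with the linearized one. We can then solve~\eqref{iso} to second order without inverting its linearization, see Theorem~\ref{quadthm}, and this is enough for an iteration.

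Several other ideas are borrowed. Producing a metric by oscillations is due to Nash~\cite{nash}, and absorbing the errors in the amplitudes to K\"all\'en~\cite{kallen}. Superpositions of characteristic waves generate source terms in the work of Huneau and Luk~\cite{hl} on the Einstein equations. Coron and Cr\'epeau~\cite{cc} use nonlinear terms to reach directions that a linearized control problem misses. Lemma~\ref{elllem} is a variant of the computation of the normal operator of a Radon transform, see~\cite{gs}. The functional in Proposition~\ref{model} is a version of Grigoriev's knapsack functional~\cite{grig}, and positive functionals whose kernels have no base points appear in Blekherman~\cite{blek}.

\section{The Linearized System}

In what follows $n\ge4$, and $g_0$ is a constant non-degenerate metric on $\br^n$. The dot denotes the scalar product on $\br^{s_n}=\br^n\oplus\br^{s_n-n}$ which is $g_0$ on the first summand and Euclidean on the second. It is extended bilinearly to complex vectors. With $B(v,w)_{ij}=\frac12(\partial_iv\cdot\partial_jw+\partial_jv\cdot\partial_iw)$ we have
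\begin{equation}\label{expand}
\Cal D(f+v)=\Cal Df+Lv+B(v,v)\qquad Lv=2B(f,v).
\end{equation}

Assume that $\Cal Df$ is close to $g_0$ and that the components $\II_{ij}$ of the second fundamental form span the normal space, which is Euclidean. The symmetric matrices $\sigma$ with $\sum\sigma_{ij}\II_{ij}=0$ then form a space of dimension $n$. Locally we choose a basis $A=(A^1,\dots,A^n)$ for it, depending smoothly on the $2$-jet of $f$. For symmetric tensors $h$ we put $Ah=(\sum_{i,j} A^k_{ij}h_{ij})_k\in\br^n$, and we let $A^+$ be a right inverse of this map, also smooth in the $2$-jet.

On normal fields we have $Lv=-2\,\II\cdot v$, which is a bijection onto the kernel of $A$. Thus there is a unique normal field $\Cal Nh$ with $L\Cal Nh=h-A^+Ah$. For a covector field $T$, let $T^\sharp$ be the tangent field with $2T^\sharp\cdot\partial_if=T_i$, so that $LT^\sharp=\frac12(\nabla_iT_j+\nabla_jT_i)$. If we define
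$$PT=ALT^\sharp\qquad \Cal VT=T^\sharp-\Cal NLT^\sharp$$
then
\begin{equation}\label{reduce}
L(\Cal VT+\Cal Nh)=h+A^+(PT-Ah).
\end{equation}
Here $P$ is a real $n\times n$ system of order one. Its principal symbol is $iP(x,\xi)$, where $P(x,\xi)$ has the rows $A^k(x)\xi$. Let $p=\det P(x,\xi)$, let $M(x,\xi)$ be the adjugate matrix and put $M=M(x,\partial)$. Then $Q=PM$ has real coefficients and principal symbol $i^np\id_n$, and
\begin{equation}\label{reduce2}
L\Cal VMU=A^+QU.
\end{equation}
Thus $M$ serves as a symmetrizer where $\partial_\xi p\ne0$.

\begin{exe}\label{nosym}
At a generic point of corank two, the model symbol is a real $2\times2$ matrix $P$ whose entries are independent coordinates. If $\im MP\ge-CP^*P$ near $P=0$, then $M(0)X$ is Hermitian for every real matrix $X$. Taking $X=a\,{}^tb$ we find that $M(0)a$ is parallel to every $b\neq0$. Hence $M(0)=0$, and~\eqref{qs} fails.
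\end{exe}

We now freeze $x$ and regard the $A^k$ as quadratic forms in $\xi$. We write $A(\xi,\xi)\in\br^n$ for their values, $\partial_\eta=\w{\eta,\partial_\xi}$ and
$$\Sigma=\{\xi\in\br^n\setminus0:\ dp(\xi)=0\}.$$
By Euler's identity, $p=0$ on $\Sigma$.

\begin{defn}\label{admdef}
A covector $\xi\in\br^n$ is {\em resonant} with $\eta\in\br^n\setminus0$ if $p$ and $\partial_\eta p$ vanish at $\xi$ and have linearly independent differentials there. The system $A$ is {\em admissible} if $\dim\Sigma\le n-4$ and if for every $\eta\ne0$ there are finitely many $\xi^i$, resonant with $\eta$, such that
\begin{equation}\label{poscond}
\sum_i\w{A(\xi^i,\xi^i),u}^2\ge c\mn u^2-C\mn{{}^tP(\eta)u}^2\qquad u\in\br^n
\end{equation}
for some $c>0$.
\end{defn}

\begin{rem}\label{kerrem}
Condition~\eqref{poscond} holds for every $\eta\ne0$ if and only if, whenever $\eta\ne0$ and $\sigma\ne0$ in the span of $A$ satisfy $\sigma\eta=0$, there is a $\xi$ resonant with $\eta$ such that $\sigma(\xi,\xi)\ne0$. This is an open condition on $A$.
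\end{rem}

In fact, ${}^tP(\eta)u=\sigma\eta$ when $\sigma=\sum u_kA^k$, and~\eqref{poscond} is equivalent to positivity on the kernel, as in the proof of \cite[Proposition~2.14]{de}. The normalized pairs $(\eta,\sigma)$ form a compact set, and resonant points persist under perturbations by the implicit function theorem.

Let $\Cal S^j$ be the space of real forms of degree $j$ in $\xi$.

\begin{defn}
The system $A$ is {\em flat} if there is a linear form $\Lambda$ on $\Cal S^4$ which vanishes on $\sum A^k\Cal S^2$ and has $\Lambda(\sigma^2)>0$ for every $\sigma\in\Cal S^2$ outside the span of $A$.
\end{defn}

\begin{prop}\label{model}
For every $n\ge4$ there is a flat admissible system.
\end{prop}

\begin{proof}
Let $A_c$ consist of the forms $\xi_k^2-c^{-1}(\xi_1+\dots+\xi_n)^2$, where $n-1<c<n$ and $c$ is close to $n$.

First we show that all systems near $A_c$ are flat. Write $c=n+n(n-1)\alpha$ with a small $\alpha<0$. Let $\Lambda$ be $1$, $\alpha$ or $\beta$ on the monomials with zero, two or four odd exponents. It vanishes on $(\xi_k^2-\xi_n^2)\Cal S^2$. Modulo the forms $\xi_k^2-\xi_n^2$, a basis for $\Cal S^2$ is given by $\xi_n^2$ and $z_{ij}=\xi_i\xi_j-\alpha\xi_n^2$, $i<j$, and we have $\Lambda(\xi_n^2z_{ij})=0$. The Gram matrix of the $z_{ij}$ has the entries $1-\alpha^2$, $\alpha-\alpha^2$ or $\beta-\alpha^2$ when the pairs have two, one or no indices in common. Its eigenvalues are
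$$1+2(n-2)\alpha+\tbinom{n-2}2\beta-\tbinom n2\alpha^2,\qquad 1+(n-4)\alpha-(n-3)\beta,\qquad 1-2\alpha+\beta.$$
The corresponding eigenspaces are spanned by the constant vector, the vectors $(t_i+t_j)$ with $\sum t_i=0$, and the vectors orthogonal to these. Choose $\beta<0$ so that the first eigenvalue vanishes. The second is then positive. The third is close to $1-\binom{n-2}2^{-1}>0$ when $n\ge5$, and equals $6\alpha^2-6\alpha>0$ when $n=4$. Since $2\sum z_{ij}\equiv(\sum\xi_i)^2-c\xi_n^2$, the system $A_c$ is flat.

The forms in $A_c$ have no common zero in $\mathbf C^n\setminus0$, since $c$ is not an integer. Thus they form a regular sequence, as do all nearby systems $A$, and $\sum A^k\Cal S^2$ has the constant dimension $ns_n-\binom n2$. We may therefore let $\Lambda$ depend continuously on $A$, and it remains positive on a complement of the span of $A$.

Next, we verify the condition in Remark~\ref{kerrem} for $A_c$. Put $\xi_0=-\sum_1^n\xi_i$, $\eta_0=-\sum_1^n\eta_i$, $a_0=c$ and $a_1=\dots=a_n=1$. The span of $A_c$ consists of the forms
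$$\sigma=\sum_0^nw_i\xi_i^2\qquad\text{with}\quad\sum_0^na_iw_i=0.$$
We have $\sigma\eta=0$ if and only if $w_i\eta_i$ is independent of $i$, and $cp=\sum_0^n a_i\prod_{l\ne i}\xi_l$. Assume that $\sigma\ne0$, that $\sigma\eta=0$ and that $\sigma$ vanishes at all points resonant with $\eta$.

For a triple of indices $I=\{i,j,k\}$, the form $K_I=a_i\xi_j\xi_k+a_j\xi_i\xi_k+a_k\xi_i\xi_j$ in $\xi_I=(\xi_i,\xi_j,\xi_k)$ has signature $(+,-,-)$. We claim that
\begin{equation}\label{triple}
K_I(\eta)<0\implies w_l+w_m=0\quad\text{for all distinct }l,m\notin I.
\end{equation}
Take a point where $\xi_I=0$ and $\xi_l\ne0$ for $l\notin I$. Complete $\xi_I$ to a linear coordinate system, keep the other coordinates fixed and put $\xi_I=tz$. As $t\to0$, the polynomials $t^{-2}p$ and $t^{-1}\partial_\eta p$ in $z$ converge to $K_I(z)$ and $\partial_{\eta}K_I(z)$, times a non-zero constant. If $K_I(\eta)<0$, then the plane $\partial_\eta K_I=0$ cuts the cone $K_I=0$ transversally along two real lines. By the implicit function theorem, our point is a limit of resonant points. Hence $\sigma$ vanishes when $\xi_I=0$, which gives~\eqref{triple}.

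Suppose that $w_i\eta_i=0$ for all $i$. Choose $i,j$ with $\eta_i\eta_j<0$, choose $k\ne l$ with $w_kw_l\ne0$, and let $m$ be a fifth index. Since $\eta_k=\eta_l=0$, we obtain from~\eqref{triple} that $w_l+w_m=w_k+w_m=0$. Then $\eta_m=0$, so $w_k+w_l=0$ too. This gives $w_k=0$, a contradiction.

Otherwise we may assume that $w_i\eta_i=1$ for all $i$, so the numbers $u_i=a_i/\eta_i$ have sum zero. Each sign occurs at least twice among the $\eta_i$. Indeed, if $\eta_i$ were alone with its sign, the Cauchy--Schwarz inequality would give $a_i=\sum_{l\ne i}|\eta_l|\sum_{l\ne i}|u_l|\ge n^2$. Let $|u_k|$ be minimal, with $u_k<0$ after a change of all signs. If $u_i,u_j>0$ then $K_I(\eta)=\eta_i\eta_j\eta_k(u_i+u_j+u_k)<0$, so the remaining $\eta_l$ are pairwise opposite. This is impossible when $n\ge5$. When $n=4$ it shows that three of the $\eta_i$ are positive, and by varying $i,j$ that $\eta$ is a multiple of a permutation of $(1,1,1,-1,-2)$. Then $\sum u_i=0$ forces $c=5/2$ or $c=4$, which is excluded.

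Finally, $(A,\xi)\mapsto P(\xi)$ is a submersion when $\xi\ne0$. By the transversality theorem there are systems $A$ arbitrarily close to $A_c$ for which $\xi\mapsto P(\xi)$ is transversal to the manifolds of matrices of given rank. Then $\Sigma$ is the set where the corank is at least two, and it has codimension at least four. This completes the proof.
\end{proof}

We fix a flat admissible system $A$ for the rest of the paper.

\begin{lem}\label{formal}
There exists $f_0\in C_0^\infty(\br^n,\br^{s_n})$ which has the system $A$ at the origin, such that $\Cal Df_0-g_0$ vanishes of infinite order there. For any smooth $h$ there is a $w\in C_0^\infty$ such that $Lw-h$ vanishes of infinite order at the origin, where $L$ is the linearization at $f_0$. When $h$ is in a bounded subset of $C^\infty$, one can choose $w$ in a bounded subset of $C_0^\infty$.
\end{lem}

\begin{proof}
The form $\Lambda$ makes $\Cal S^2/\operatorname{span}A$ a Euclidean space of dimension $s_n-n$. Let $\II_{ij}$ be the class of $\xi_i\xi_j$. Since $\II_{ij}\cdot\II_{kl}$ is symmetric in all indices, the Gauss equations show that $x\mapsto(x,\frac12\sum\II_{ij}x_ix_j)$ has zero curvature at the origin. In normal coordinates we get a map $f$ with the same $2$-jet and $\Cal Df=g_0+O(|x|^3)$.

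Since $p\not\equiv0$, we can solve $PT=Ah$ in formal power series, with zero data on a non-characteristic hyperplane. By~\eqref{reduce} this solves $Lw=h$ formally, and $w=O(|x|^j)$ if $h=O(|x|^j)$. Then $B(w,w)=O(|x|^{j+1})$ for $j\ge3$, so we may correct $f$ order by order. Borel's theorem, whose proof is uniform on bounded sets, gives both statements.
\end{proof}

\section{Solvability at Simple Characteristics}

Our functions will depend on a large parameter $\mu$, and constants will be independent of it. Let $X_r=\{|x|<r\}$, let $|u|_j$ be the $C^j$ norm, and let $\mn u_{(s)}$ be the norm in the Sobolev space $H_{(s)}$, with $\mn u=\mn u_{(0)}$. We write $u\prec\nu$ if
$$\mn u_{(j)}\le C_j\mu^{C}\nu^j\qquad j=0,1,\dots$$
on the domain of $u$, with $C$ independent of $j$. Let $S_\nu=S(D/\nu)$, where $S\in C_0^\infty(X_2)$ is real, even and equal to one on $X_1$. If $u\prec\nu$ on $\br^n$ and $\delta>0$, then $u-S_{\nu\mu^\delta}u=O(\mu^{-\infty})$. By the spectrum of a function we mean the support of its Fourier transform.

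\begin{prop}\label{solver}
Let $\mu^{1+\delta}\le\nu\le\mu^2$ with $\delta>0$, and let $\wt Q$ be an $n\times n$ differential operator of bounded order on $X_r$ with full symbol
$$\nu q(x,\theta)\id_n+q_0(x,\theta)\qquad\theta=\eta/\nu$$
where $q$ is real. Assume that the coefficients of $q$, $\partial_xq$ and $q_0$ have $C^j$ norms at most $C_j\mu^j$ for all $j$, and that $\w{e,\partial_\theta q}\ge c_0>0$ for $|\theta|\le3$ and some unit vector $e$. Then there is a $\rho_0>0$, depending only on $r$, $c_0$, $C_0$ and the order, with the following property. For any $N$ and any $h\in L^2$ with spectrum in $\ol X_\nu$, there is a $w$ with spectrum in $\ol X_{3\nu}$ such that
$$\mn w\le C_N\mn h\qquad\mn{\wt Qw-h}_{L^2(X_{\rho_0})}\le C_N\mu^{-N}\mn h.$$
\end{prop}

\begin{proof}
We estimate the adjoint with an exponential weight, as in the proof of \cite[Theorem~2.17]{de}. To localize the estimate we let the exponent become infinite, as is usual for the propagation of singularities. After the dilation $x\mapsto\mu x$ we are in the standard semiclassical calculus, with parameter $\hbar=\mu/\nu\le\mu^{-\delta}$. The adjoint $\wt Q^*$ satisfies the same conditions with the same $q$.

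Let $Z=|\theta|^2+C\w{e,x}$, with $C$ so large that $\{q,Z\}=\partial_\theta q\,\partial_xZ-\partial_xq\,\partial_\theta Z\ge1$ for $|\theta|\le3$. Choose $\rho_0<r/3$ with $4C\rho_0\le1$, and $\chi\in C_0^\infty(X_{2\rho_0})$ equal to one near $\ol X_{\rho_0}$. For $2\le t\le3$, let $W_t$ have the symbol
$$w_t=\chi(x)\exp\bigl(-\gamma/(t-Z)\bigr)\quad\text{when }Z<t$$
and $w_t=0$ otherwise. On its support we have $|\theta|<2$ and $t-Z<4$.

Let $u\in C_0^\infty(X_{\rho_0})$. Terms containing derivatives of $\chi$ then contribute $O(\mu^{-\infty})\mn u$, and we omit such errors in the next two estimates. Modulo $O(\hbar)$, the symbol of $[\wt Q^*,W_t]$ is $-i\{q,w_t\}=i\gamma(t-Z)^{-2}\{q,Z\}w_t$. If $t<t'$ then $w_{t'}$ is elliptic on the support of $w_t$ over $\ol X_{\rho_0}$. The sharp G\aa rding inequality therefore gives
$$\im\w{[\wt Q^*,W_t]u,W_tu}\ge\frac\gamma{16}\mn{W_tu}^2-C\hbar\mn{W_{t'}u}^2.$$
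The symbol of $\wt Q-\wt Q^*$ is bounded in the calculus when $|\theta|\le3$, so
$$|\im\w{\wt Q^*W_tu,W_tu}|\le C'\mn{W_tu}^2$$
with $C'$ independent of $\gamma$. For a large fixed $\gamma$ we obtain
$$\mn{W_tu}^2\le C\mn{W_t\wt Q^*u}^2+C\hbar\mn{W_{t'}u}^2+C_N\mu^{-N}\mn u^2.$$
We iterate this with finitely many increasing values of $t$. Since $w_2>0$ when $|\theta|\le1$ and $|x|\le\rho_0$, the result is
$$|\w{u,h}|\le C_N\mn h\bigl(\mn{\Pi\wt Q^*u}+\mu^{-N}\mn u\bigr)$$
where $\Pi$ is a real Fourier cutoff, equal to one for $|\theta|\le2$ and supported in $|\theta|\le3$. By the Hahn--Banach theorem, $h=\wt Q\Pi w'+\mu^{-N}w''$ in $X_{\rho_0}$ with $\mn{w'}+\mn{w''}\le C_N\mn h$. We take $w=\Pi w'$.
\end{proof}

Next, we choose the characteristics that will carry the waves. This choice depends only on the system $A$ at the origin. Let $\xi^0$ be resonant with $\eta^0$. In suitable linear coordinates $x=(y,t)$, the zeros of $p$ near $\xi^0$ are given by $\xi(\zeta)=(\zeta,\tau(\zeta))$, $\zeta\in\br^{n-1}$, and $\xi^0=\xi(\omega^0)$. Resonance means that
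$$\eta^0=\xi'(\omega^0)\zeta^0\qquad\text{with}\quad\tau''(\omega^0)\zeta^0\ne0.$$
For generic $e_1,e_2,e_3\in\br^{n-1}$ we have $\w{\tau''(\omega^0)\zeta^0,e_i}\ne0$ for each $i$. Also, the vectors $\xi'(\omega^0)e_i$ span a three-dimensional space disjoint from $\Sigma$, since $\Sigma$ is a semialgebraic cone of dimension at most $n-4$.

By a {\em patch} we mean a small parallelepiped $\Omega$ of points $\omega=\omega^0+\sum s_ie_i$, together with two smooth cutoff functions. The first is $0\le\varpi\in C_0^\infty(\Omega)$ with $\varpi(\omega^0)>0$. The second is $\psi(\zeta)\ge0$, homogeneous of degree zero with $\psi(\zeta^0)>0$. We take $\Omega$ and the support of $\psi$ so small that the following holds.
\begin{itemize}
\item[(a)] For each $i$, the map $(s_i,\zeta)\mapsto\xi'(\omega)\zeta$ is a diffeomorphism in a conic neighborhood of the supports, when the other $s_j$ are fixed.
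\item[(b)] The directions of the non-zero vectors $\xi(\omega)\pm\xi(\omega')$, $\omega,\omega'\in\Omega$, stay in a compact set disjoint from $\Sigma$.
\item[(c)] There is an $a^0\in\br^n$ with $M(\xi(\omega))a^0\ne0$ in $\ol\Omega$.
\end{itemize}

The vector $T=M(\xi)a^0$ in (c) is in the kernel of $P(\xi)$. The symmetrization of $\xi\otimes T$ is thus a non-zero element of the kernel of $A$, and $\Cal N$ maps it to a normal vector $\mathbf n(\omega)\ne0$. Put
$$\ell_0(\omega)=|\mathbf n(\omega)|^2A(\xi(\omega),\xi(\omega)).$$
Let $\gamma_\Omega(\eta)\,d\eta$ be the image of the measure $\varpi\psi\,\ell_0{}^t\ell_0\,d\omega\,d\zeta$ under the submersion $(\omega,\zeta)\mapsto\xi'(\omega)\zeta$. The matrix $\gamma_\Omega\ge0$ is smooth and homogeneous of degree $-1$, and its kernel at $\eta^0$ is orthogonal to $A(\xi^0,\xi^0)$. By~\eqref{poscond} and the compactness of the sphere, we can choose finitely many patches so that
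\begin{equation}\label{gammapos}
\gamma_0(\eta)=|\eta|^{-3}P(\eta)\,{}^tP(\eta)+(2\pi)^n\sum_\Omega\gamma_\Omega(\eta)\ge c|\eta|^{-1}\id_n\qquad c>0.
\end{equation}
Dilating $\Omega$ only multiplies $\gamma_\Omega$ by a positive constant. We dilate the patches by factors with large ratios. Then $\xi(\omega)\pm\xi(\omega')$ is non-zero and satisfies (b) also when $\omega$ and $\omega'$ belong to different patches. The patches are now fixed, and the dependence on them is often left out of the notation.

We shall use the parameters
\begin{equation}\label{param}
\nu_0=\mu^{1.002}\qquad\nu_*=\mu^{1.01}\qquad\lambda=\mu^{1.4}\qquad d=2n+3.
\end{equation}
The following are chosen in this order: large integers $J$ and $k$ depending only on $n$, a small $r>0$ and a small ball $\Cal U$ around $f_0$ in the $C^k$ norm, and finally a small $\rho>0$. None of them depends on $\mu$ or $N$. We only consider smooth $f\in\Cal U$, and we let $\chi_0\in C_0^\infty(X_{2r})$ be equal to one on $X_r$.

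For $f\in\Cal U$ and $\zeta$ in a conic neighborhood of a patch, let $\varphi(x,\zeta)$ solve
$$p(x,\partial_x\varphi)=0\qquad\varphi|_{t=0}=\w{y,\zeta}$$
in $X_{3r}$, with $\partial_x\varphi$ close to $\xi(\zeta)$. Since $Q$ has scalar principal part, the transport equations give an amplitude $a=\sum_0^Ja_l$, with $a_l$ homogeneous of degree $-l$, such that
\begin{equation}\label{wkb}
Q(e^{i\varphi}a)=O(|\zeta|^{n-2-J})\qquad a|_{t=0}=a^0.
\end{equation}
These functions are obtained by solving ordinary differential equations and inverting diffeomorphisms. The usual tame estimates for these operations show the following when $|\zeta|\cong1$. All derivatives of $\varphi$ and $a_l$ up to an order which tends to infinity with $k$ are Lipschitz continuous functions of $f\in\Cal U$, and
\begin{equation}\label{tame}
\text{their $C^j$ norms in $x$ are at most $C_j(1+|f|_{k+j})$ for all $j$.}
\end{equation}
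In the next two lemmas we also assume that
\begin{equation}\label{band}
|f|_{k+j}\le K_j\mu^j\qquad j=0,1,\dots
\end{equation}
and the constants may depend on $N$ and on the sequence $K_j$.

\begin{lem}\label{waves}
For any $N$ and any $\zeta$ at distance $O(\nu_*)$ from $\lambda\Omega$, there is an amplitude $b(x,\zeta)\prec\nu_0$ such that $|b-a|_{n+2}\le C\mu^{-d}$ and $Q(e^{i\varphi}b)=O(\mu^{-N})$ in $L^2(X_\rho)$.
\end{lem}

\begin{proof}
Proposition~\ref{solver} applies to $\wt Q=i^{-n}\lambda^{1-n}e^{-i\varphi}Qe^{i\varphi}$ with $\nu=\nu_0$. Indeed, the eikonal equation gives
$$q=\nu_0^{-1}\lambda^{1-n}p(x,\partial_x\varphi+\nu_0\theta)=\int_0^1\w{\theta,\partial_\xi p\bigl(x,(\partial_x\varphi+s\nu_0\theta)/\lambda\bigr)}\,ds,$$
and the other terms in the symbol of $e^{-i\varphi}Qe^{i\varphi}$ are $O(\lambda^{n-1})$. The derivatives are estimated by~\eqref{tame}. The function $h=-\chi_0\wt Qa$ is $O(\lambda^{-J-1})$ and $h\prec\mu$. We apply the proposition to $S_{\nu_0/2}h$ and put $b=a+w$. The bound on $b-a$ follows from Bernstein's inequality if $J$ is large. The operator and $h$ are continuous in $\zeta$, so we may take $w$ piecewise constant in $\zeta$, which makes $b$ measurable.
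\end{proof}

\begin{lem}\label{cross}
Let $\Phi=\varphi(x,\lambda\omega)\pm\varphi(x,\lambda\omega')$, where $\omega$ and $\omega'$ are points of the patches. If the patch is the same and the sign is negative, assume that $|\omega-\omega'|\ge c\mu^{-0.38}$. If $h\prec\nu_*$ is bounded, then for any $N$ there is a $U$ with spectrum in $X_{C\lambda}$ such that $\mn U\le C$ and $QU-e^{i\Phi}h=O(\mu^{-N})$ in $L^2(X_\rho)$.
\end{lem}

\begin{proof}
Let $\eta_1=d\Phi(0)$ and $\kappa=|\eta_1|$. Then $c\mu^{1.02}\le\kappa\le C\lambda$ and $|\Phi''|_j\le C_j\kappa\mu^j$, where $C_0$ only depends on $\Cal U$. By (b), there is a fixed $c_1>0$ such that Proposition~\ref{solver} applies to $i^{-n}\kappa^{1-n}e^{-i\w{x,\eta_1}}Qe^{i\w{x,\eta_1}}$, with
$$\nu=c_1\kappa\qquad q=c_1^{-1}p(x,\eta_1/\kappa+c_1\theta).$$
For small $\rho$ we have $|d\Phi-\eta_1|\le\nu/4$ in $X_{2\rho}$. Cut off $h$ to this ball. Integration by parts shows that the Fourier transform of $e^{i\Phi-i\w{x,\eta_1}}h$ is rapidly decreasing and $O(\mu^{-\infty})$ outside $X_{\nu/2}$, since each step gains at least a factor $C\nu_*/\kappa\le C\mu^{-0.01}$. We apply the proposition to the remaining part.
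\end{proof}

\section{Solvability of the Quadratic System}

We can now solve~\eqref{iso} to second order. It is essential that the frequency $\lambda$ of the solution is smaller than $\mu^{3/2}$, and that the exponent $m_0$ below is independent of $N$.

\begin{thm}\label{quadthm}
There is an $m_0$, depending only on $n$, with the following property. For every $f_*\in\Cal U$ and large $\mu$ there is a symmetric tensor $H=H(f_*,\mu)$ on $X_\rho$ with
\begin{equation}\label{Hest}
|H|_j\le C_j(1+|f_*|_{k+j})\qquad j=0,1,\dots
\end{equation}
such that the following holds. Assume that $f\in\Cal U$ satisfies~\eqref{band} and $|f-f_*|_k\le\mu^{-d}$. Assume that $h\prec\mu$ on $X_\rho$ and that $|h-H|\le\mu^{-d}$ on $X_{\rho'}$, where $\rho/2\le\rho'\le\rho$. Then for any $N$ and large enough $\mu$ there exist $v,w\in C_0^\infty(\br^n,\br^{s_n})$ such that
\begin{gather}
|v|_j+|w|_j\le C_j\mu^{m_0}\lambda^j\qquad j=0,1,\dots\label{vwest}\\
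|Lv|+|Lw+B(v,v)-h|\le C\mu^{-N}\qquad\text{on }X_{\rho'-1/\mu}\label{quadeq}
\end{gather}
where $L$ is the linearization at $f$. The constants in~\eqref{vwest}--\eqref{quadeq} and the lower bound on $\mu$ depend only on $N$, the sequence $K_j$ and the constants in $h\prec\mu$.
\end{thm}

Before the proof we study the effect of modulating a wave. Let
$$V^0(\zeta)=\lambda^{-n-1}\Cal VM\bigl(e^{i\varphi(\cdot,\zeta)}a(\cdot,\zeta)\bigr).$$
For $\omega\in\Omega$ and $|\zeta|\le C\nu_*$ we have
$$AB\bigl(V^0(\lambda\omega+\zeta),\ol{V^0(\lambda\omega)}\bigr)=e^{i\Psi}\ell\qquad\Psi=\varphi(x,\lambda\omega+\zeta)-\varphi(x,\lambda\omega).$$
Here $\ell$ is a smooth function of $(x,\omega,\zeta/\lambda,1/\lambda)$, which equals $\ell_0(\omega)$ at $(0,\omega,0,0)$ when $f=f_0$. Let $\psi_\mu\ge0$ be a symbol of order zero obtained by cutting off $\psi$ to $1\le|\zeta|\le2C\nu_*$, and equal to $\psi$ for $2\le|\zeta|\le C\nu_*$, with a large fixed $C$. Define
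\begin{gather*}
F_\omega\beta(x)=\chi_0(x)\int e^{i\Psi}\ell\,\beta(\zeta)\,d\zeta\qquad Y(\omega)=F_\omega\psi_\mu F_\omega^*\ge0\\
G=\chi_0P\w D^{-3}P^*\chi_0+\sum_\Omega\int\varpi(\omega)Y(\omega)\,d\omega.
\end{gather*}
We write $\mn\cdot_*$ for the operator norm from $H_{(-1/2)}$ to $H_{(1/2)}$.

\begin{lem}\label{elllem}
The following holds uniformly for $f\in\Cal U$ and large $\mu$.
\begin{itemize}
\item[(i)] $F_\omega\psi_\mu^{1/2}$ has norm $O(\nu_*^s)$ from $L^2$ to $H_{(s)}$, $0\le s\le1$. Thus $\mn{Y(\omega)}_*\le C\nu_*$.
\item[(ii)] $\mn{\int\varpi Y\,ds_i}_*\le C$ on every coordinate line in a patch.
\item[(iii)] There is an operator $E$ with symbol supported in $|\eta|\le2\nu_*$, bounded from $H_{(1/2)}$ to $H_{(-1/2)}$, such that
$$GE=\chi_0(2x)S_{\nu_*}+R$$
where $R$ is bounded from $H_{(s)}$ to $H_{(s+1)}$ for $s=\pm1/2$. If $z\prec\nu$ and $\nu\ge\mu$, then $Ez\prec\nu$.
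\end{itemize}
\end{lem}

\begin{proof}
We use the calculus of $S^m_{1,0}$ symbols, see \cite[Section~18.1]{ho}. Only a fixed number of seminorms is needed, and these are bounded uniformly when $k$ is large. Taylor's formula gives
$$\Psi(x,\omega,\zeta)-\Psi(x',\omega,\zeta)=\w{x-x',\Theta}\qquad\Theta=\Cal M(x,x',\omega,\zeta/\lambda)\zeta$$
where $\Cal M$ is a smooth matrix. As a function of $(\omega,\zeta)$, the symbol $\Theta$ is as close as we wish to $\xi'(\omega)\zeta$ in $S^1$ when $r$ and $\Cal U$ are small and $\mu$ is large.

For fixed $t=t'$ we can use the first $n-1$ components of $\Theta$ as new variables instead of $\zeta$. The kernel of $Y(\omega)$ then becomes that of an operator of order zero in $y$. This gives (i) for $s=0$ after integration in $t$. A differentiation in $x$ replaces the amplitude by $\nu_*$ times a bounded symbol, which gives the case $s=1$, and the other cases follow by interpolation.

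On a coordinate line we can use $\eta=\Theta$ as new variables instead of $(s_i,\zeta)$. Indeed, $|\Theta|\cong|\zeta|$, and on each shell where $|\zeta|$ has a given order of magnitude the rescaled map is a small $C^1$ perturbation of the map in (a). The Jacobian is of size $|\zeta|$. Thus $\int\varpi Y\,ds_i$ is a pseudodifferential operator of order $-1$, which proves (ii).

By integrating over the lines we find that $G=\gamma(x,D)$ modulo order $-2$, where $\gamma\in S^{-1}$ is obtained by putting $x'=x$ in the amplitude. For $x\in X_r$ and $C\le|\eta|\le2\nu_*$, the difference $|\eta|(\gamma-\gamma_0)$ is as small as we wish. Hence $\gamma$ is elliptic there by~\eqref{gammapos}. Cut off $\chi_0(2x)S(\eta/\nu_*)\gamma^{-1}$ to $|\eta|\ge C$, and convolve it in $x$ with an even mollifier at scale $1/\mu$. Since $\nu_*\le\mu^2$, the convolution changes this symbol by a bounded symbol of order zero. The resulting operator $E$ satisfies (iii), the last statement by Leibniz' rule.
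\end{proof}

We cannot use all $\omega$ at once, because Lemma~\ref{cross} needs separated frequencies. We shall pick a sample by means of the matrix Bernstein inequality \cite[Theorem~1.4]{tropp}. If $Z_j$ are independent Hermitian $m\times m$ matrices with mean zero, $\mn{Z_j}\le R_0$ and $\mn{\sum\mathbf EZ_j^2}\le\sigma^2$, then
\begin{equation}\label{bernstein}
\mathbf P\Bigl(\mn{\textstyle\sum Z_j}\ge t\Bigr)\le2m\exp\bigl(-t^2/(2\sigma^2+2R_0t/3)\bigr).
\end{equation}

\begin{lem}\label{sample}
For every $f_*\in\Cal U$ and large $\mu$ there are $O(\mu^{9/8})$ points $\omega_j$ in the patches, and weights $c_j>0$ with bounded sum, such that points in the same patch have distance at least $c\mu^{-0.38}$ and
\begin{equation}\label{sampleest}
\Bigl\Vert\sum_jc_jY(\omega_j)-\sum_\Omega\int\varpi Y\,d\omega\Bigr\Vert_*\le C\mu^{-0.005}
\end{equation}
for every $f\in\Cal U$ with $|f-f_*|_k\le\mu^{-d}$.
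\end{lem}

\begin{proof}
We treat one patch, and first take $f=f_*$. Divide the space of $(s_1,s_2,s_3)$ into cubes with side $\mu^{-3/8}$, and remove the slabs of points within $\mu^{-0.38}$ of the dividing planes. Each of the three families of slabs is a union of coordinate lines, of total measure $O(\mu^{-0.005})$. Since $Y\ge0$, Lemma~\ref{elllem}(ii) shows that the removed set contributes $O(\mu^{-0.005})$ to the integral.

Let $c_j=O(\mu^{-9/8})$ be the integrals of $\varpi$ over the remaining cubes, omitting those that vanish. In each cube choose $\omega_j$ independently with density $\varpi/c_j$. Then $\sum c_jY(\omega_j)$ has the remaining integral as its mean. The operators $\wt Y_j=c_j\w D^{1/2}Y(\omega_j)\w D^{1/2}\ge0$ on $L^2$ have norms at most $R_0=C\mu^{-0.115}$, and
$$\sum\mathbf E\wt Y_j^2\le R_0\sum\mathbf E\wt Y_j\le CR_0.$$
By Lemma~\ref{elllem}(i), $F_\omega\psi_\mu^{1/2}$ maps the unit ball to functions supported in $X_{2r}$ with $H_{(1)}$ norm $O(\nu_*)$. By truncating Fourier series, we can approximate these within $\mu^{-2}$ in $H_{(1/2)}$ from a fixed space of dimension $O(\mu^{7n})$. Up to a total error $O(\mu^{-1})$ we may thus regard the $\wt Y_j$ as matrices of that size. With $t=\mu^{-0.05}$, the right-hand side of~\eqref{bernstein} is $O(\mu^{7n}\exp(-c\mu^{0.015}))<1$. This gives~\eqref{sampleest} for some choice of the points.

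When $f_*$ is replaced by $f$, the kernel of $F_\omega$ changes by $O(\nu_*^2\mu^{-d})$ in the $C^1$ norm in $x$. Thus $Y(\omega)$ changes by $O(\nu_*^{2+n/2}\mu^{-d})=O(\mu^{-1})$, and~\eqref{sampleest} remains true.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{quadthm}]
Take the points and weights in Lemma~\ref{sample} and put
$$H=\sum_jc_jB\bigl(V^0(\lambda\omega_j),\ol{V^0(\lambda\omega_j)}\bigr)$$
with the waves computed for $f_*$. The phases cancel, so~\eqref{Hest} follows from~\eqref{tame}. All other objects in the proof are computed for $f$.

Define $V(\zeta)$ in the same way as $V^0(\zeta)$, but with the amplitude $b$ in Lemma~\ref{waves}, and let $V_j=V(\lambda\omega_j)$. Then
\begin{equation}\label{mean}
H'=\sum_jc_jB(V_j,\ol V_j)=H+O(\mu^{-d})\qquad H'\prec\nu_0.
\end{equation}
Let $\chi\in C_0^\infty(X_{2\rho})$ be one on $X_\rho$, and let $\chi_1\in C_0^\infty(X_{3\rho})$ be one on $X_{2\rho}$. We take both to be dilates of fixed functions. Let $\chi_\mu\in C_0^\infty(X_{\rho'})$ be one on $X_{\rho'-1/\mu}$, with $|\chi_\mu|_j\le C_j\mu^j$.

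For $z\in H_{(1/2)}(\br^n,\br^n)$ we put $u=E\chi_1z$ and
\begin{gather*}
\beta_j=\tfrac12\psi_\mu F_{\omega_j}^*u\qquad v_j=V_j+\int V(\lambda\omega_j+\zeta)\beta_j(\zeta)\,d\zeta\\
T=\re\w D^{-3}P^*\chi_0u\qquad\Cal F(z)=PT+A\Bigl(\sum_jc_jB(v_j,\ol v_j)-H'\Bigr).
\end{gather*}
Our first aim is to make the residual
\begin{equation}\label{resid}
\Cal R(z)=\chi_\mu A(h-H')-(1-\chi)z-\chi\Cal F(z)
\end{equation}
small. Since $\Cal R(0)\prec\nu_0$, we get from~\eqref{mean} that $\mn{\Cal R(0)}_{(1/2)}\le C\mu^{1-d}$.

The map $\chi\Cal F$ on $H_{(1/2)}$ is the sum of a linear and a quadratic term. Lemma~\ref{elllem} gives $\mn{\beta_j}_{L^1}\le C\nu_*^{n/2}\mn z_{(1/2)}$, so the quadratic term has norm $O(\nu_*^{n+1})=O(\mu^{2n})$. The same bound shows that replacing $b$ by $a$ changes the linear term by $O(\nu_*^{1+n/2}\mu^{-d})$. By~\eqref{sampleest}, the linear term is therefore $\chi\re GE\chi_1z$, up to an operator of norm $O(\mu^{-0.005})$. With $Kz=-\chi\re R\chi_1z$ we have
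\begin{equation}\label{linpart}
(1-\chi)z+\chi\re GE\chi_1z=(1-K)z-\chi(1-S_{\nu_*})\chi_1z.
\end{equation}
By Sobolev's inequality, $\mn{\chi_1z}\le C\rho^{1/2}\mn z_{(1/2)}$, and multiplication by $\chi$ is bounded on $H_{(1/2)}$ uniformly in $\rho$. We can thus fix $\rho$ so small that $K$ has norm at most $1/2$ on $H_{(1/2)}$. It is also bounded from $H_{(1/2)}$ to $H_{(3/2)}$.

Let $I=200N$, $\delta=0.001/I$ and $\nu_i=\nu_0\mu^{2i\delta}$, so that $\nu_I=\mu^{1.004}$. Starting with $z_0=0$ we define
$$z_{i+1}=z_i+S_{\nu_{i+1}}(1-K)^{-1}\Cal R(z_i)\qquad 0\le i<I.$$
Assume by induction that $\mn{z_i}_{(1/2)}\le C\mu^{1-d}$ and $\mn{\Cal R(z_i)}_{(1/2)}\le C\mu^{1-d}$. Then $z_i\prec\nu_i$, so $u\prec\nu_i$ and $T\prec\nu_i$. We have $|\partial_x\Psi|\cong|\zeta|$ and $|\partial_x\Psi|_j\le C_j|\zeta|\mu^j$. Integration by parts in $F^*_{\omega_j}u$ then shows that $\beta_j(\zeta)=O(\mu^{-\infty})$ when $|\zeta|\ge\nu_i\mu^\delta$. Consequently
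\begin{equation}\label{freq}
e^{-i\varphi(x,\lambda\omega_j)}v_j\prec\nu_i\mu^\delta\qquad\Cal R(z_i)\prec\nu_i\mu^\delta
\end{equation}
and $(1-S_{\nu_{i+1}})\Cal R(z_i)=O(\mu^{-\infty})$. Since $(1-K)^{-1}=1+K(1-K)^{-1}$ and $K$ gains one derivative, we find that
$$\mn{(1-K)(z_{i+1}-z_i)-\Cal R(z_i)}_{(1/2)}\le C\mu^{-1}\mn{\Cal R(z_i)}_{(1/2)}+O(\mu^{-\infty}).$$
The last term in~\eqref{linpart} is $O(\mu^{-\infty})$ for $z=z_{i+1}-z_i$. The quadratic term changes by $O(\mu^{2n+1-d})\mn{\Cal R(z_i)}_{(1/2)}$. Altogether,
$$\mn{\Cal R(z_{i+1})}_{(1/2)}\le C\mu^{-0.005}\mn{\Cal R(z_i)}_{(1/2)}+O(\mu^{-\infty})$$
which continues the induction. For $z=z_I$ we obtain from~\eqref{resid} that
\begin{equation}\label{slow}
PT+A\sum_jc_jB(v_j,\ol v_j)=Ah+O(\mu^{-N})\qquad\text{in }L^2(X_{\rho'-1/\mu}).
\end{equation}

Now let $v=\sum(2c_j)^{1/2}\re v_j$. By~\eqref{reduce2} and Lemma~\ref{waves} we have $Lv=O(\mu^{2-N})$ in $L^2(X_\rho)$. The difference
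$$AB(v,v)-A\sum_jc_jB(v_j,\ol v_j)$$
is the real part of a sum of $O(\mu^3)$ terms, coming from $B(v_j,v_l)$ and from $B(v_j,\ol v_l)$ with $j\ne l$. By~\eqref{freq} and the separation of the points, each term has the form $e^{i\Phi}h'$ with $\Phi$ and $h'$ as in Lemma~\ref{cross}. Let $U$ be the real part of the sum of the solutions given by that lemma, and put
$$w=\Cal V(T-MU)+\Cal N\bigl(\chi_\mu h-B(v,v)\bigr).$$
By~\eqref{reduce} and~\eqref{slow} we have $Lw+B(v,v)-h=O(\mu^{3-N})$ in $L^2(X_{\rho'-1/\mu})$.

Finally we multiply $v$ and $w$ by $\chi$. The functions $v$, $T$ and $U$ satisfy~\eqref{vwest} with an exponent depending only on $n$, by their construction and Bernstein's inequality. So does $\chi_\mu h$ by interpolation, since it is bounded and $\chi_\mu h\prec\mu$. This proves~\eqref{vwest}. The errors thus have $C^1$ norms bounded by a fixed power of $\mu$. As $N$ is arbitrary, interpolation with the $L^2$ estimates gives~\eqref{quadeq}, which finishes the proof.
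\end{proof}

\section{Isometric Embeddings}

Recall that the index of a metric is the number of its negative eigenvalues.

\begin{thm}\label{mainthm}
Let $g$ be a $C^\infty$ Riemannian metric on a manifold of dimension $n\ge4$. Then every point has a neighborhood with a $C^\infty$ isometric embedding in the Euclidean space $\br^{n(n+1)/2}$. The same holds for a pseudo-Riemannian metric, when $\br^{n(n+1)/2}$ is given a constant metric of the same index as $g$.
\end{thm}

\begin{exe}
Every smooth four-dimensional space-time is locally isometric to a submanifold of the ten-dimensional Minkowski space.
\end{exe}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Choose coordinates with the point at the origin, and let $g_0=g(0)$. If $f$ induces the metric $g(sx)$ near the origin, then $sf(x/s)$ induces $g$. We may therefore assume that $g$ is as close to $g_0$ as we wish, and that it stays in a bounded subset of $C^\infty(\ol X_\rho)$.

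We use the sequences
$$\mu_{i+1}=\mu_i^{1.42}\qquad\varepsilon_i=\mu_i^{-m_i}\qquad\rho_{i+1}=\rho_i-1/\mu_i\qquad i\ge1$$
where $\rho_1=\rho$. The integer $m_1$ is large, depending only on $n$, and each $m_{i+1}$ is either $m_i$ or $m_i+1$. The number $\mu_1$ is chosen last, and is so large that $\rho_i\ge\rho/2$. We shall find a metric $\wt g$, equal to $g$ near the origin, and maps $f_i\in\Cal U$ such that
\begin{gather}
|f_i|_{k+j}\le K_j\mu_i^j\quad\text{for all }j\qquad|f_i-f_{i-1}|_k\le\mu_i^{-d}\label{ind1}\\
|\wt g-\Cal Df_i-\varepsilon_iH_i|\le\tfrac12\varepsilon_i\mu_i^{-d}\qquad\text{on }X_{\rho_i}\label{ind2}
\end{gather}
where $H_i=H(f_{i-1},\mu_i)$. The constants $K_j$ and the bounds on the derivatives of $\wt g$ will be independent of $i$ and $\mu_1$.

By~\eqref{Hest}, $H_1$ stays in a bounded subset of $C^\infty$. Lemma~\ref{formal} gives a $w_0$ in a bounded subset of $C_0^\infty$ such that
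$$e=\Cal Df_0-g_0+\varepsilon_1(Lw_0+H_1)$$
vanishes of infinite order at the origin. Put $f_1=f_0+\varepsilon_1w_0$ and $\wt g=g+(1-\chi_0(x/t))e$, where $0<t<1$. Then
$$\wt g-\Cal Df_1-\varepsilon_1H_1=g-g_0-\chi_0(x/t)e-\varepsilon_1^2B(w_0,w_0).$$
Here $\chi_0(x/t)e$ is bounded in $C^\infty$ and tends to zero with $t$. Given a large $\mu_1$, we get \eqref{ind1}--\eqref{ind2} for $i=1$ by taking $t$ and $g-g_0$ small.

Assume that $f_i$ has been found, and write $\mu$, $\varepsilon$ and $m$ for $\mu_i$, $\varepsilon_i$ and $m_i$. Let
$$h=\varepsilon^{-1}(\wt g-\Cal Df_i-\varepsilon_{i+1}H_{i+1}).$$
By~\eqref{ind1} and~\eqref{Hest} we have $|h|_j\le C_j\mu^{m+j}$. Since $\varepsilon_{i+1}/\varepsilon\le\mu^{-0.42m}$, we get from~\eqref{ind2} that $|h-H_i|\le\mu^{-d}$ on $X_{\rho_i}$. Apply Theorem~\ref{quadthm} with $f_*=f_{i-1}$, $f=f_i$ and $N=2m$, and put
$$\wt f=f_i+\varepsilon^{1/2}v+\varepsilon w\qquad f_{i+1}=S_{\mu_{i+1}}\wt f.$$
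We have $|\wt f|_j\le C_{j,m}\mu^{m_0+1.4j}$ for all $j$, and $1.4<1.42$. Thus $f_{i+1}-\wt f=O(\mu^{-\infty})$ in every $C^j$ norm, with constants depending on $m$ but not on $i$. By~\eqref{expand},
$$\Cal D\wt f-\Cal Df_i=\varepsilon^{1/2}Lv+\varepsilon\bigl(Lw+B(v,v)\bigr)+2\varepsilon^{3/2}B(v,w)+\varepsilon^2B(w,w).$$
It follows from \eqref{vwest}--\eqref{quadeq} that
$$|\wt g-\Cal Df_{i+1}-\varepsilon_{i+1}H_{i+1}|\le C_m\mu^{2m_0+3-1.5m}\qquad\text{on }X_{\rho_{i+1}}.$$
If $m_1$ is large, then $1.5m-2m_0-3>1.42(m+1+d)$ for all $m\ge m_1$. Hence there is a threshold $\mu(m)$, independent of $i$ and $\mu_1$, above which we obtain~\eqref{ind2} for $i+1$, and also
\begin{equation}\label{incr}
|f_{i+1}-f_i|_j\le\mu^{-m/4}\qquad j\le m/10.
\end{equation}
For large $m_1$ this gives the second inequality in~\eqref{ind1}, and it keeps $f_{i+1}$ in $\Cal U$ when $\mu_1$ is large. Since $|\wt f|_k\le|f_0|_k+1$, the smoothing gives the first inequality in~\eqref{ind1}, with constants depending only on $f_0$ and $S$.

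We take $\mu_1\ge\mu(m_1)$. We put $m_{i+1}=m_i+1$ if $\mu_{i+1}\ge\mu(m_i+1)$, and $m_{i+1}=m_i$ otherwise. Then the induction never stops, and $m_i\to\infty$. By~\eqref{incr} the maps $f_i$ converge in $C^\infty$ to a map $f$, and~\eqref{ind2} gives $\Cal Df=\wt g$ on $X_{\rho/2}$. Thus $f$ is an isometric immersion for $g$ near the origin, and it is an embedding of a smaller neighborhood.
\end{proof}

\begin{thebibliography}{99}

\bibitem{blek} G. Blekherman, \emph{Nonnegative polynomials and sums of squares}, J. Amer. Math. Soc. \textbf{25} (2012), 617--635.

\bibitem{bgy} R. Bryant, P. Griffiths and D. Yang, \emph{Characteristics and existence of isometric embeddings}, Duke Math. J. \textbf{50} (1983), 893--994.

\bibitem{cartan} \'E. Cartan, \emph{Sur la possibilit\'e de plonger un espace riemannien donn\'e dans un espace euclidien}, Ann. Soc. Polon. Math. \textbf{6} (1927), 1--7.

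\bibitem{ccswy} G.-Q. Chen, J. Clelland, M. Slemrod, D. Wang and D. Yang, \emph{Isometric embedding via strongly symmetric positive systems}, Asian J. Math. \textbf{22} (2018), 1--40.

\bibitem{cc} J.-M. Coron and E. Cr\'epeau, \emph{Exact boundary controllability of a nonlinear KdV equation with critical lengths}, J. Eur. Math. Soc. \textbf{6} (2004), 367--398.

\bibitem{de} N. Dencker, \emph{The solvability and subellipticity of systems of pseudodifferential operators}, arXiv preprint, 2008.

\bibitem{gy} J. Goodman and D. Yang, \emph{Local solvability of nonlinear partial differential equations of real principal type}, manuscript, 1988.

\bibitem{greene} R. E. Greene, \emph{Isometric embeddings of Riemannian and pseudo-Riemannian manifolds}, Mem. Amer. Math. Soc. \textbf{97} (1970).

\bibitem{grig} D. Grigoriev, \emph{Complexity of Positivstellensatz proofs for the knapsack}, Comput. Complexity \textbf{10} (2001), 139--154.

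\bibitem{gr} M. Gromov and V. Rokhlin, \emph{Embeddings and immersions in Riemannian geometry}, Russian Math. Surveys \textbf{25} (1970), no.~5, 1--57.

\bibitem{gs} V. Guillemin and S. Sternberg, \emph{Geometric asymptotics}, Amer. Math. Soc., Providence, 1977.

\bibitem{hk} Q. Han and M. Khuri, \emph{The linearized system for isometric embeddings and its characteristic variety}, Adv. Math. \textbf{230} (2012), 263--293.

\bibitem{ho} L. H\"ormander, \emph{The analysis of linear partial differential operators III}, Springer, Berlin, 1985.

\bibitem{hl} C. Huneau and J. Luk, \emph{High-frequency backreaction for the Einstein equations under polarized $U(1)$-symmetry}, Duke Math. J. \textbf{167} (2018), 3315--3402.

\bibitem{janet} M. Janet, \emph{Sur la possibilit\'e de plonger un espace riemannien donn\'e dans un espace euclidien}, Ann. Soc. Polon. Math. \textbf{5} (1926), 38--43.

\bibitem{kallen} A. K\"all\'en, \emph{Isometric embedding of a smooth compact manifold with a metric of low regularity}, Ark. Mat. \textbf{16} (1978), 29--50.

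\bibitem{long} Z. Long, \emph{Smooth local isometric embeddings in dimension four}, arXiv:2611.10598, 2026.

\bibitem{nm} G. Nakamura and Y. Maeda, \emph{Local smooth isometric embeddings of low-dimensional Riemannian manifolds into Euclidean spaces}, Trans. Amer. Math. Soc. \textbf{313} (1989), 1--51.

\bibitem{nash} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. \textbf{60} (1954), 383--396.

\bibitem{openai} OpenAI, \emph{A smooth metric with no local isometric immersion into three-space}, preprint, github.com/openai/math, 2026.

\bibitem{poole} T. E. Poole, \emph{The local isometric embedding problem for $3$-dimensional Riemannian manifolds with cleanly vanishing curvature}, Comm. Partial Differential Equations \textbf{35} (2010), 1802--1826.

\bibitem{tropp} J. A. Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. \textbf{12} (2012), 389--434.

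\bibitem{wang} Wang, \emph{Smooth local isometric and conformal embeddings in optimal dimension}, preprint, hexagon:2610.00378v4, 2026, as cited in~\cite{long}.

\end{thebibliography}

\end{document}
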